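\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bk}{\Bbbk}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{pbm}[thm]{Problem}
\newtheorem*{rem}{Remark}

\title[Foliations and the Thurston-Bennequin inequality in dimension five]
{Every contact $5$-manifold converges to a foliation and
violates the convex Thurston-Bennequin inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove three results:
i) every cooriented contact structure on a closed $5$-manifold converges
smoothly to a codimension one foliation,
ii) the standard $S^5$ contains a Liouville hypersurface with disconnected
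boundary, and
iii) every open subset of a contact $5$-manifold contains convex hypersurfaces
which violate the Thurston-Bennequin inequality by any prescribed amount.
The last result disproves, in dimension five, Mori's conjecture that the
standard sphere is convex-tight.
\end{abstract}

\maketitle

\section{Introduction}
In \cite{Mori}, Mori deformed certain high dimensional contact structures to
foliations, and found exotic contact structures on $S^5$ which violate a convex
version of the Thurston-Bennequin inequality. He conjectured that the standard
sphere satisfies this inequality. We show that in dimension five both phenomena
occur for \emph{all} contact structures.
\begin{enumerate}
\item[i)] In \S2, we prove that every cooriented contact structure on a closed
$5$-manifold converges to a smooth foliation (Theorem \ref{convergence}).
In dimension three this is due to Mori \cite{Mori3} and Etnyre \cite{Etnyre}.
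The higher dimensional theorem of \cite{Mori} requires a special closed $1$-form
on the binding of a supporting open book. Later work such as \cite{BM,CG,GY}
treats particular classes of foliations and obstructions to approximating them.
\item[ii)] In \S3, we fold a Liouville hypersurface with disconnected boundary
into a convex hypersurface which violates the inequality. This works in all
dimensions greater than three.
\item[iii)] In \S4, we embed a torus bundle Liouville domain of Mitsumatsu
\cite{Mitsumatsu} and Geiges \cite{Geiges} as a hypersurface in the standard $S^5$
(Theorem \ref{embedding}). This answers, for $S^5$, a question raised in
\cite[\S6.4]{Mori}.
\item[iv)] In \S5, we deduce our main result, that every contact $5$-manifold
violates the convex Thurston-Bennequin inequality in each of its open subsets
(Theorem \ref{main}). The examples of \cite{Mori} come from Lutz twists and are
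not fillable; see \cite{MNW} for their generalization. The violating hypersurface
in a Darboux chart given in \cite{MoriNC} is not convex. Breen \cite{Breen}
perturbed its closed version to a convex one, and noted that this does not
disprove the inequality.
\end{enumerate}
Both main proofs use Anosov maps of the torus, but \S2 and \S\S3--5 can be read
independently. We do not settle either question in dimension seven or more;
the obstacles are explained in \S5.2.

All contact structures are cooriented, and $\lambda_0=x\,dy-y\,dx$ denotes the
standard $1$-form on $\C$.

\section{Convergence of five dimensional contact structures}

\begin{defn}
A contact structure $\xi$ on a closed manifold converges to a foliation if there
is a smooth family $\{\alpha_t\}_{0\le t\le1}$ of nowhere vanishing $1$-forms such
that $\ker\alpha_0=\xi$, $\alpha_t$ is contact for $t<1$, and
$\alpha_1\wedge d\alpha_1=0$.
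\end{defn}

This property is invariant under homotopies of $\xi$ through contact structures.
The aim of this section is

\begin{thm}\label{convergence}
Every contact structure on a closed $5$-manifold converges to a foliation.
\end{thm}

We first allow the binding of an open book to carry a transversely affine
foliation. Then we produce such a binding by taking a double cover.

\subsection{Open books defined by functions}
For a $1$-form $\alpha$ on a closed oriented manifold $M^{2n+1}$ and a map
$F:M\to\C$, put
$$
A(\alpha,F)=F^*\lambda_0\wedge(d\alpha)^n,\qquad
J(\alpha,F)=F^*d\lambda_0\wedge\alpha\wedge(d\alpha)^{n-1}.
$$
Neither form changes when a constant multiple of $F^*\lambda_0$ is added to
$\alpha$. For $\alpha_K=\alpha+KF^*\lambda_0$ we have
\begin{equation}\label{addK}
\alpha_K\wedge(d\alpha_K)^n=\alpha\wedge(d\alpha)^n+K(A+nJ).
\end{equation}

\begin{defn}
The pair $(\alpha,F)$ is positive if $J\ge0$ and $A+nJ>0$ everywhere.
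Its binding is $N=F^{-1}(0)$.
\end{defn}

We write $F=\sqrt\rho\,e^{i\theta}$. For a positive pair, $J>0$ along $N$. So $0$
is a regular value, $\alpha|N$ is contact, and a tube $\{\rho\le\rho_0\}$ is a
product $N\times D^2$ on which $F$ is the second coordinate $z$. Off $N$ we have
$A+nJ=\rho^{n+1}d\theta\wedge(d(\alpha/\rho))^n$, so $d\theta\ne0$. By
\eqref{addK}, $\alpha_K$ is contact for large $K$. Its isotopy class is unchanged
when $\alpha$ varies through positive pairs, and it is the class of $\ker\alpha$
if $\alpha$ is contact.

By Giroux's theorem \cite{Giroux,BCHH}, every closed contact manifold has a contact
form $\alpha$ and an open book $(N,\theta)$ such that $\alpha|N$ is a positive
contact form and $d\theta\wedge(d\alpha)^n>0$ off $N$. This gives a positive pair:
take $F=\varrho e^{i\theta}$, where $\varrho$ is a non-decreasing function of the
normal radius, equal to the radius near $N$ and constant outside a small tube.

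The next observation is taken from the treatment of holomorphic functions in
\cite{CNP}.

\begin{lem}\label{rescale}
Suppose that $J\ge0$, that $J>0$ on $F^{-1}(0)$, and that $A>0$ wherever $J=0$.
Then $(\alpha,e^{c|F|^2}F)$ is positive for large $c$.
\end{lem}

\begin{proof}
For the new function, $A+nJ$ becomes $e^{2c\rho}(A+n(1+2c\rho)J)$, and $J$ keeps
its sign. The open sets where this form is positive increase with $c$ and cover
$M$.
\end{proof}

\begin{lem}\label{normal}
Let $(\alpha,F)$ be positive, and let $\{\beta_t\}_{0\le t<1}$ be a smooth family of
contact forms on $N$, with $\beta_0$ homotopic to $\alpha|N$ through contact forms.
Then there are $\rho_1>0$ and a smooth family of positive pairs $(\gamma_t,F)$ such
that $\gamma_t=\beta_t$ on $\{\rho\le\rho_1\}$, and $\gamma_0$ is homotopic to
$\alpha$ through positive pairs.
\end{lem}

\begin{proof}
Let $\beta$ be the pull-back of $\alpha|N$ to the tube. Consider
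$\alpha+\tau\chi(|z|/\delta)(\beta-\alpha)$, where $0\le\tau\le1$ and $\chi$ is a
cut-off function supported in $[0,1)$ and equal to $1$ near $0$. On
$\{|z|\le\delta\}$, its restrictions to the slices $N\times\{z\}$ are
$O(\delta)$-close to $\beta$ in $C^1$. Hence
$J=d\lambda_0\wedge\beta\wedge(d\beta)^{n-1}+O(\delta)$. All components of its
differential are bounded, except that of $dx\wedge dy$, which does not contribute
to $A$. Hence $A=O(\delta)$. So we may assume that $\alpha=\beta$ on a tube.

Suppose first that $\beta_0=\beta$. Let $\kappa(\rho)$ be non-decreasing, equal to
$0$ for $\rho\le\rho_1$ and to $1$ near the boundary of this tube. Put
$$
\gamma_t=e^{-L(t)\kappa(\rho)}\beta_{t(1-\kappa(\rho))}
$$
on the tube, and $\gamma_t=e^{-L(t)}\alpha$ elsewhere. On the tube $J>0$, and $A$ is
a non-negative multiple of
$d\rho\wedge d\theta\wedge(L\beta_\tau+t\dot\beta_\tau)\wedge(d\beta_\tau)^{n-1}$,
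where $\tau=t(1-\kappa)$. So $A\ge0$ there if $L(t)$ is large. Shrinking $L(0)$ to
zero joins $\gamma_0$ to $\alpha$. In general we apply this construction twice,
first to a path from $\beta$ to $\beta_0$.
\end{proof}

\subsection{Transversely affine bindings}

\begin{thm}\label{affine}
Let $(\alpha,F)$ be a positive pair on $M^{2n+1}$ with $\alpha$ contact. Suppose
that its binding $N$ carries a closed $1$-form $\eta$ and a smooth family
$\{\beta_t\}_{0\le t\le1}$ of $1$-forms such that
\begin{enumerate}
\item[i)] $\beta_t$ is contact for $t<1$, and $\beta_0$ is homotopic to $\alpha|N$
through contact forms,
\item[ii)] $\omega=\beta_1$ is nowhere zero and $d\omega=\omega\wedge\eta$,
\item[iii)] $\eta\wedge(d\beta_t)^{n-1}=0$ for all $t$.
\end{enumerate}
Then $\ker\alpha$ converges to a foliation which has a compact leaf $N\times S^1$.
\end{thm}

The convergence theorem of \cite{Mori} is the case where $\eta=0$ and $\beta_t$ is
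linear in $t$.

\begin{proof}
Take $\gamma_t$ and $\rho_1$ from Lemma \ref{normal}, and fix $0<c<\rho_1$. Choose
smooth functions of $\rho$ as follows.
\begin{itemize}
\item $u$ is defined on $[0,c)$, vanishes near $0$, and equals
$\exp\exp(1/(c-\rho))$ near $c$.
\item $a$ is non-increasing, is positive on $[0,c)$, equals $1/u'$ just below $c$,
and vanishes for $\rho\ge c$.
\item $b=au$ on $[0,c)$, and $b=0$ for $\rho\ge c$.
\item $e=au'$ on $[0,c)$, and $e$ is supported in $[0,\rho_1)$.
\item $g$ is non-decreasing, vanishes exactly on $[0,c]$, and equals $\rho$ near
$\rho_1$.
\end{itemize}
This is possible because $1/u'$ and $u/u'$ are flat at $c$. Note that $e(c)=1$. Put
$$
\sigma_t=a\beta_t+b\eta+e\,d\rho+g\,d\theta\quad\textrm{on }\{\rho\le\rho_1\},
\qquad \sigma_t=F^*\lambda_0\quad\textrm{elsewhere}.
$$
For $\rho<c$ we have $\sigma_1=a\Omega$, where $\Omega=\omega+du+u\eta$ is nowhere
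zero and $d\Omega=\Omega\wedge\eta$. For $\rho\ge c$, the form $\sigma_1$ is nowhere
zero and is pulled back from $\C$. Thus $\sigma_1$ defines a foliation, and
$\{\rho=c\}$ is a leaf.

Choose a smooth function $K(t)>0$ on $[0,1)$ such that
$\gamma_t'=\gamma_t+K(t)F^*\lambda_0$ is contact. We claim that
$\tau\sigma_t+\e\gamma_t'$ is contact for all $\tau\ge0$, $\e>0$ and $t<1$. Outside
$\{\rho\le\rho_1\}$ this follows from \eqref{addK}. Inside, put $P=\tau a+\e$ and
$Q=\tau g+\e K\rho$. By iii), the contact volume is
$$
nP^{n-1}(PQ'-P'Q)\,d\rho\wedge d\theta\wedge\beta_t\wedge(d\beta_t)^{n-1},
$$
and this is positive.

Finally choose $\e(t)>0$ decaying so fast that $\e(t)\gamma_t'$ extends by zero to a
smooth family on $[0,1]$. Put $\alpha_t=\sigma_t+\e(t)\gamma_t'$. Letting $\tau$ go
from $1$ to $0$ joins $\alpha_0$ to $\e(0)\gamma_0'$, and hence to $\alpha$, through
contact forms.
\end{proof}

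\subsection{Doubling the binding}
Let $(\beta,s)$ be a positive pair on $N^{2n-1}$. Consider the branched double cover
$$
\pi:\widehat N=\{(p,w)\in N\times\C\mid w^2=s(p)\}\to N,
\qquad\textrm{and put}\quad\mu=w^*\lambda_0 .
$$

\begin{lem}\label{double}
Let $(\alpha,Z)$ be a positive pair on $M^{2n+1}$, $n\ge2$, with $\alpha$ contact and
with binding $N$. Let $(\beta,s)$ be a positive pair on $N$, with $\beta$ homotopic
to $\alpha|N$ through contact forms. Then, for arbitrarily small $\delta'>0$, there
is a positive pair $(\alpha',F)$ on $M$ whose binding is
$(\widehat N,\pi^*\beta+\delta'\mu)$, with $\alpha'$ homotopic to $\alpha$ through
contact forms.
\end{lem}

\begin{proof}
By Lemma \ref{normal} and \eqref{addK}, we can take a contact form $\alpha'$ such
that $(\alpha',Z)$ is positive and $\alpha'=\beta+K\lambda_0$ on a tube
$N\times D^2$, where $K>0$ and $Z=z$. Put $\rho=|Z|^2$ and
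$$
F=Z^2-\delta\chi(\rho)s,
$$
where $\chi$ is supported in the tube and equals $1$ near $0$. We check the
hypotheses of Lemma \ref{rescale} for small $\delta>0$.

They hold outside the tube, because $J(\alpha',Z^2)=4\rho J(\alpha',Z)$ and
$A(\alpha',Z^2)=2\rho A(\alpha',Z)$. On the part of the tube where $\chi\ne1$, we
have $J>0$ and $F\ne0$ by continuity. Where $\chi=1$, expanding
$F^*d\lambda_0=i\,dF\wedge d\bar F$ gives
$$
J(\alpha',F)=(4\rho+O(\delta\rho))\,d\lambda_0\wedge\beta\wedge(d\beta)^{n-1}
+(n-1)K\delta^2\,d\lambda_0\wedge J(\beta,s).
$$
Indeed, the cross terms of $dF\wedge d\bar F$ are $O(\delta|z|)$, and they contribute
only through their product with $K\lambda_0\wedge(d\beta)^{n-1}=O(|z|)$. Thus
$J\ge0$, with equality only where $z=0$ and $J(\beta,s)=0$. At such a point $s\ne0$,
so $F\ne0$, and
$$
A(\alpha',F)=nK\delta^2\,d\lambda_0\wedge A(\beta,s)>0.
$$
Now rescale $F$ by Lemma \ref{rescale}. The substitution $z=\sqrt\delta\,w$ identifies
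its zero set with $(\widehat N,\pi^*\beta+K\delta\mu)$.
\end{proof}

\subsection{A double cover with an affine limit}
The following construction is modelled on the singularity
$w^2=(x^3+y^2)(x^2+y^3)$, whose link is a $Sol$-manifold. See \cite{Mori,Kasuya} for
the contact geometry of such links.

\begin{prop}\label{cover}
Every closed contact $3$-manifold $N$ has, after an isotopy, a contact form $\beta$
and a positive pair $(\beta,s)$ with the following property. There are forms $\eta$
and $\beta_t$ on $\widehat N$ which satisfy {\rm i)--iii)} of Theorem \ref{affine},
with $\pi^*\beta+\delta\mu$ in place of $\alpha|N$, for all small $\delta>0$.
\end{prop}

\begin{proof}
We treat each component of $N$ separately, and take a supporting open book with
connected binding. Write
$$
N=N_1\cup(T^2\times[0,3])\cup N_2,\qquad (\theta_1,\theta_2,r)\in T^2\times[0,3],
$$
where $N_1$ is a tube around the binding, fibered by the longitude $\theta_1$, and
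$N_2$ is fibered by the page angle $\theta_2$. The Thurston-Winkelnkemper
construction gives $\beta$ with $d\theta_j\wedge d\beta>0$ on $N_j$ and
$$
\beta=a(r)d\theta_1+b(r)d\theta_2,\qquad a,b>0,\quad a'<0<b'
$$
on $T^2\times[0,3]$. Here the orientation is $vol=d\theta_1\wedge dr\wedge d\theta_2$,
and we are free to choose the Reeb direction $(b',-a')$ in the open first quadrant.
We take it parallel to $f_1=(2,3)$ on the layer $E_1=T^2\times[0,1]$, parallel to
$f_2=(3,2)$ on the layer $E_2=T^2\times[2,3]$, and in the cone spanned by $f_1$ and
$f_2$ on $T^2\times[1,2]$.

\emph{The function $s$.} Put $\psi_1=3\theta_1-2\theta_2$ and
$\psi_2=-2\theta_1+3\theta_2$, so that $d\psi_j(f_j)=0$. Let $\tau:[0,1]\to[0,1]$ be
non-decreasing, equal to $0$ near $0$ and to $1$ near $1$, with $\tau'>0$ where
$\tau=1/2$. Put $s=e^{5i\theta_j}$ on $N_j$, and $s=e^{2i(\theta_1+\theta_2)}h$ on
$T^2\times[0,3]$, where
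$$
h=\begin{cases}
\tau(r)+(1-\tau(r))e^{i\psi_1}&(0\le r\le1),\\
1&(1\le r\le2),\\
1-\tau(r-2)+\tau(r-2)e^{i\psi_2}&(2\le r\le3).
\end{cases}
$$
The zero set of $s$ consists of one Reeb orbit in each layer. At these zeros,
$h^*d\lambda_0$ is a positive multiple of $d\psi_1\wedge dr$ on $E_1$ and of
$dr\wedge d\psi_2$ on $E_2$, and so is $d\beta$. Hence $J(\beta,s)>0$ there.
Elsewhere $\arg s$ increases along the Reeb flow. After making $|s|$ constant outside
small tubes around the zeros, as in \S2.1, we obtain a positive pair.

\emph{The cover.} The preimage of $T^2\times[1,2]$ consists of two copies $T_+$ and
$T_-$ of it. The preimage of $E_j$ is a circle bundle, with fibers parallel to $f_j$,
over the double cover $P_j$ of the annulus $\{(r,\psi_j)\}$ branched at the zero of
$h$. This $P_j$ is a pair of pants. Its boundary circles face $T_+$, $T_-$ and
$\pi^{-1}(N_j)$. Choose a closed $1$-form $\nu_j$ on $P_j$ which vanishes near the
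third circle and satisfies
$$
\nu_1=\pm d\psi_1,\qquad \nu_2=\mp d\psi_2\qquad\textrm{near }T_\pm .
$$
It exists because the boundary periods sum to zero. Pull it back to
$\pi^{-1}(E_j)$ and extend it by zero over $\pi^{-1}(N_j)$.

For $0\le u\le u_0=1/\sqrt5$, put $\kappa_u=d\theta_j+u\nu_j$ on
$\pi^{-1}(N_j\cup E_j)$. At the two ends of $T_\pm$, this form has the constant
coefficients
$$
q_1=(1\pm3u,\ \mp2u),\qquad q_2=(\pm2u,\ 1\mp3u)
$$
in the basis $d\theta_1,d\theta_2$. On $T_\pm$ we put $\kappa_u=(1-\chi)q_1+\chi q_2$,
where $\chi(r)=\tau(r-1)$.

\emph{The contact condition.} On $T_\pm$ we have
$$
\kappa_u\wedge d\kappa_u=\chi'(1-5u^2)\,vol\ge0,\qquad
\beta\wedge d\kappa_u=\chi'\{a(1\mp u)+b(1\pm u)\}\,vol\ge0 .
$$
Also $\kappa_u\wedge d\beta>0$ there, because the values of $q_1$ and $q_2$ on $f_1$
and $f_2$ are $2$, $3+5u$ or $3-5u$, all of which are positive. On
$\pi^{-1}(N_j\cup E_j)$ the form $\kappa_u$ is closed, and
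$\kappa_u\wedge\pi^*d\beta=\pi^*(d\theta_j\wedge d\beta)$, since $\nu_j$ and
$\pi^*d\beta$ both come from the surface $P_j$ on $\pi^{-1}(E_j)$. Therefore
$$
\gamma=\sigma\kappa_u+\e\pi^*\beta\qquad(\sigma\ge0,\ \e>0)
$$
satisfies $\gamma\wedge d\gamma>0$ off the branch locus $\{w=0\}$. Along the branch
locus we have $\mu=0$ and $\gamma\wedge d\mu>0$. So $\gamma+\delta\mu$ is contact for
all small $\delta>0$, locally uniformly in $(\sigma,u,\e)$. Put
$$
\beta_t=\kappa_{tu_0}+(1-t)\pi^*\beta+\delta(t)\mu,
$$
where $\delta(t)$ is smooth on $[0,1]$, positive and small enough for $t<1$, and zero
at $t=1$. Letting $\sigma$ go from $1$ to $0$ at $t=0$ proves i).

\emph{The limit.} For $u=u_0$ we have $q_2=c^{\pm1}q_1$ on $T_\pm$, where
$c=2u_0/(1+3u_0)>0$. Thus $\omega=\kappa_{u_0}$ is nowhere zero, is closed outside
$T_\pm$, and equals $G_\pm(r)q_1$ on $T_\pm$, where $G_\pm=1-\chi+c^{\pm1}\chi>0$. Put
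$\eta=-d\log G_\pm$ on $T_\pm$ and $\eta=0$ elsewhere. Then ii) holds. On $T_\pm$ the
form $\beta_t$ is $T^2$-invariant, so $dr\wedge d\beta_t=0$. This proves iii).
\end{proof}

\begin{proof}[Proof of {\rm Theorem \ref{convergence}}]
Take a positive pair for the given contact structure. Apply Proposition \ref{cover}
to its binding, then Lemma \ref{double}, and then Theorem \ref{affine}.
\end{proof}

\begin{rem}
In dimension five, the hypothesis of \cite{Mori} says that the Reeb field of the
binding is tangent to the kernel of a non-singular closed $1$-form. This forces each
component of the binding to be a torus bundle. So the hypothesis fails for every open
book with Weinstein pages as soon as $\pi_1(M)$ is not solvable.
\end{rem}

\section{Liouville hypersurfaces and the inequality}

We use the following notions from \cite[\S4]{Mori}.

\begin{defn}
Let $\Sigma$ be a compact connected oriented hypersurface in a contact manifold
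$(M^{2n+1},\ker\alpha)$, with $\partial\Sigma\ne\emptyset$. It has contact-type
boundary if its characteristic foliation points outwards along $\partial\Sigma$. Such
a $\Sigma$ is convex if some contact vector field $Z$ is positively transverse to it
and satisfies $\alpha(Z)>0$ on $\partial\Sigma$. Its negative region is
$\Sigma_-=\Sigma\cap\{\alpha(Z)\le0\}$. The convex Thurston-Bennequin inequality is
$$\chi(\Sigma_-)\le0 .$$
The contact structure is convex-tight if this holds for every such $\Sigma$.
\end{defn}

A compact hypersurface $W$ is a Liouville hypersurface if some contact form restricts
to a form $\lambda$ which makes $W$ a Liouville domain. The Reeb flow then gives a
neighborhood $(W\times[-\delta,\delta],\lambda+dz)$.

\begin{prop}\label{fold}
Let $n\ge2$, and let $W$ be a connected Liouville hypersurface with disconnected
boundary in a contact $(2n+1)$-manifold. For every $m\ge0$, every neighborhood of $W$
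contains a convex hypersurface $\Sigma$ with contact-type boundary such that
$\chi(\Sigma_-)=\chi(W)+m$.
\end{prop}

\begin{proof}
A standard isotropic $2$-sphere in a small Darboux ball is the core of a Liouville
hypersurface $D^*S^2\times D^{2n-4}$. Join it to $W$ by a Weinstein $1$-handle,
embedded along an isotropic arc between the boundaries. This adds $1$ to $\chi(W)$,
and the boundary stays disconnected. So we may assume that $m=0$.

Write $\partial W=\Gamma_1\sqcup\Gamma_2$ with both parts non-empty. Extend $W$
slightly by a collar, on which $\lambda=e^s\gamma$ with $\gamma$ a contact form on
$\partial W$. Take the three sheets $W\times\{-\delta/2,0,\delta/2\}$. Join the lower
and middle sheets along $\Gamma_1$, and the middle and upper sheets along $\Gamma_2$.
Each join is the product of $\Gamma_i$ with a U-shaped curve $(s(\tau),z(\tau))$ in the
collar. It runs from the outer sheet to the middle one, and $s'$ changes sign once,
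from positive to negative. We obtain a connected hypersurface $\Sigma$, which we orient
so that the two outer sheets have the symplectic orientation. Its boundary lies in the
outer sheets and is of contact type.

Let $u$ equal $1$ on the outer sheets and $-1$ on the middle sheet. On each join, let
$u(\tau)$ be non-increasing, with the same sign as $s'$, and with $u'<0$ at its zero.
Let $Z$ be a contact vector field with $\alpha(Z)|\Sigma=u$, where
$\alpha=\lambda+dz$, and put $\beta=\alpha|\Sigma$. Then
$$
\iota_Z(\alpha\wedge(d\alpha)^n)|\Sigma
=u(d\beta)^n+n\beta\wedge du\wedge(d\beta)^{n-1}.
$$
This is positive on the sheets. On the joins it equals
$ne^{ns}(us'-u')\,d\tau\wedge\gamma\wedge(d\gamma)^{n-1}$, which is also positive. So
$\Sigma$ is convex, and $\Sigma_-$ is diffeomorphic to $W$.
\end{proof}

\begin{rem}
Conversely, if $\Sigma_-\ne\emptyset$, then some component of the positive region is a
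Liouville hypersurface with disconnected boundary \cite[\S4.3]{Mori}. So
convex-tightness is equivalent to the absence of such hypersurfaces. Domains $W$ of this
kind exist in every even dimension \cite{MNW}, and $W$ is a page in
$\partial(W\times D^2)$. Hence fillable violations exist for every $n\ge2$.
\end{rem}

\section{A torus bundle domain in the standard $S^5$}

\begin{thm}\label{embedding}
The standard contact $S^5$ contains a Liouville hypersurface $Y\times[-1,1]$, where $Y$
is a $T^2$-bundle over $S^1$ with Anosov monodromy.
\end{thm}

We first find the hypersurface in the boundary of a Liouville domain $X^6$, and show
that $X$ is a flexible Weinstein domain. We then modify $X$, away from the hypersurface,
until it becomes a ball. The class of $Y$ must die in this process. For this reason we
let $Y$ double cover a non-orientable skeleton, so that only a class modulo $2$ has to be
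removed.

The domain $X$ is a twisted stabilization of a partial mapping torus in the sense of
Huang \cite{Huang}. For untwisted stabilizations of torus bundle domains,
Eliashberg-Ogawa-Yoshiyasu \cite{EOY} showed that the completion is symplectomorphic to a
flexible manifold, and Breen-Christian \cite{BC} showed that the domain itself is Weinstein
up to homotopy. We need flexibility of the domain, relative to a Lagrangian, and we prove it
directly. We use the following known facts.
\begin{enumerate}
\item[(F1)] (\cite{Murphy}, \cite[Chapter 7]{CE}) A Legendrian surface is loose if it has a
chart in which it is the product of a sufficiently small zigzag with the zero section of a
fixed disk bundle over an interval. A formal Legendrian link in a contact $5$-manifold is
isotopic to a loose Legendrian link.
\item[(F2)] (\cite[Chapter 14]{CE}) Call a Weinstein $6$-manifold flexible if its
$3$-handles are attached along loose links. A flexible domain diffeomorphic to the ball is
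Weinstein homotopic to the standard ball. In particular its boundary is the standard $S^5$.
\item[(F3)] (\cite[\S2.2]{BC}) A Liouville domain is Weinstein if the zeros of its Liouville
field have local Morse Lyapunov functions, every backward orbit converges to a zero, and there
is no cycle of connecting orbits.
\item[(F4)] (\cite[\S2]{EGL}) Suppose that the Liouville field of a Weinstein domain is tangent
to a Lagrangian $D_0$ with Legendrian boundary. Suppose that every zero lies on $D_0$ and has
the same index there as in the domain. Then the pair is homotopic to $(T^*D_0,D_0)$ with its
canonical Weinstein structure.
\end{enumerate}

\subsection{The model}
Let $T^2=(\R/2\pi\Z)^2$ and $A_0(\theta_1,\theta_2)=(\theta_2,\theta_1-\theta_2)$. Put
$A=A_0^k$ and $a=((1+\sqrt5)/2)^k$, where $k$ is a large odd number to be fixed in \S4.3. There
are independent constant $1$-forms $dq$ and $dp$, not depending on $k$, such that
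$$
dq+dp=d\theta_1,\qquad A^*dq=a^{-1}dq,\qquad A^*dp=-a\,dp .
$$
On $U=T^2\times\R\times\C\ni(\theta,s,w)$, with $w=x+iy$, put
$$
\alpha=dq+s\,dp+\lambda_0,\qquad
\Phi(\theta,s,w)=(A\theta,\,-a^{-2}s,\,-a^{-1/2}w).
$$
Then $\alpha$ is contact and $\Phi^*\alpha=a^{-1}\alpha$. The map $\Phi$ contracts $U$ to the
torus $T=\{s=w=0\}$, and it preserves the Legendrian plane $\Delta=\{\theta=0,\ y=0\}$. Its lift
$\widetilde\Phi(r,u)=(r+\log a,\Phi(u))$ to $\R\times U$ preserves $e^r\alpha$. So
$$
\widehat X=(\R\times U)/\widetilde\Phi
$$
is the completion of a Liouville domain $X$ with boundary $N=(U\setminus T)/\Phi$.

The skeleton of $X$ is the non-orientable mapping torus $Y_0=(\R\times T)/\widetilde\Phi$.
Hence, for a field $\bk$, the group $H_3(X;\bk)$ is $\bk$ in characteristic $2$ and is zero
otherwise. The symplectic bundle $TX$ is pulled back from the circle $\R/(\log a)\Z$, so it is
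trivial. Let $\zeta\in H^1(X;\Z)$ be the class of the projection to this circle.

The Lagrangian $D=(\R\times\Delta)/\widetilde\Phi$ is diffeomorphic to $S^1\times\R^2$, and
$\zeta$ generates $H^1(D;\Z)$. Its boundary at infinity is a Legendrian torus $L\subset N$.

\begin{lem}\label{W}
The set $W=\{x=0,\ y\ne0,\ |s|\le y^4\}/\Phi$ is a Liouville hypersurface in $N\setminus L$. It
is diffeomorphic to $Y\times[-1,1]$, where $Y=W\cap\{s=0\}$ is the mapping torus of $A^2$. Some
class $\phi\in H^1(N\setminus Y;\Z)$ takes the value $1$ on the meridian of $Y$.
\end{lem}

\begin{proof}
Since $\Phi$ reverses the sign of $y$, we have $W=\{x=0,\ y>0,\ |s|\le y^4\}/\Phi^2$. The function
$s/y^4$ and the form $y^{-2}(dq+s\,dp)$ are $\Phi^2$-invariant. This form is a Liouville form with
Liouville field $-\frac12y\partial_y$, along which $|s|/y^4$ increases. Clearly
$W\cap L=\emptyset$.

The pair $(s,x)$ is a section of a plane bundle over $N$, and it vanishes transversely exactly along
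$Y$. This bundle is orientable and is pulled back from the circle, so it is trivial. The argument of
the section in a trivialization gives $\phi$.
\end{proof}

\subsection{A contact handlebody around the attractor}

\begin{lem}\label{handlebody}
There is a Liouville hypersurface $V\subset U$, identified with the disk bundle
$\{|v|^2\le3\}\subset T^*T^2$ for a flat metric, such that
\begin{enumerate}
\item[i)] $T$ is a constant section with $|v|^2=2$,
\item[ii)] a thin Reeb thickening $H=V\times[-\delta,\delta]$ meets $\Delta$ exactly in the
cotangent fiber of $V$ over $\theta=0$,
\item[iii)] the zero section $\Lambda$ has a loose chart $C\subset U\setminus\Delta$.
\end{enumerate}
\end{lem}

\begin{proof}
On the hypersurface $\{w=2^{-1/2}te^{-2i\theta_1}\mid t\in\R\}$, the form $\alpha$ restricts to
$(1-t^2)d\theta_1+(s-1)dp$. For $t>-1$ this equals
$$
(1+t)(v_1\,d\theta_1+v_2\,dp),\qquad\textrm{where}\quad v_1=1-t,\quad v_2=\frac{s-1}{1+t}.
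$$
Put $V=\{v_1^2+v_2^2\le3\}$. The torus $T$ is $\{v=(1,-1)\}$, which proves i). The plane $\Delta$ is
the part of this properly embedded hypersurface lying over $\theta=0$, which proves ii).

The zero section is $\Lambda=\{s=1,\ w=2^{-1/2}e^{-2i\theta_1}\}$. Write
$dp=c_1d\theta_1+c_2d\theta_2$, where $c_2\ne0$. Near $\{s=1\}$, divide $\alpha$ by $1+c_1(s-1)$ and
$w$ by the square root of this function. The contact form becomes
$$
d\theta_1+\lambda_0+p_2\,d\theta_2,\qquad p_2=\frac{c_2(s-1)}{1+c_1(s-1)} .
$$
In these coordinates, $\Lambda$ is the product of the zero section $\{p_2=0\}$ with the Legendrian
helix $w=2^{-1/2}e^{-2i\theta_1}$ in $(S^1\times\C,\ d\theta_1+\lambda_0)$. The front $(x,\theta_1+xy)$
of the helix is
$$
\bigl(2^{-1/2}\cos2\theta_1,\ \theta_1-\tfrac14\sin4\theta_1\bigr).
$$
It is embedded, and it has four cusps which point alternately right and left. The cusps at
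$\theta_1=\pi/2$ and $\theta_1=\pi$ form a zigzag. We can shrink this zigzag as much as we like by a
front isotopy supported at heights in $(0,2\pi)$. Such an isotopy avoids the line
$\{\theta_1=0,\ y=0\}$, which lies at height $0$. Its product with the zero section therefore avoids
$\Delta$. Now (F1) and isotopy extension give iii).
\end{proof}

\subsection{A flexible Weinstein structure}

\begin{prop}\label{flexible}
For large odd $k$, there is a compactly supported exact change of the Liouville form of $\widehat X$
which makes it Weinstein and keeps it zero on $D$, with the following handle decomposition. It starts
with $X_0=T^*D_0$, where $D_0=D\cap X_0$ is a solid torus. All the remaining handles are attached away
from $D$. Exactly one of them has index $3$. It comes last, and its attaching sphere is loose in the
complement of $D$.
\end{prop}

\begin{proof}
We insert the product of $T^*T^2$ with a two dimensional birth of zeros, in the spirit of the box folds
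of \cite{BCHH,BC}.

\emph{The box.} Choose a positive function $f$ on $U$ such that $f\alpha=v\cdot d\vartheta+dz$ on $H$,
where $d\vartheta=(d\theta_1,dp)$. Put $\sigma=e^r/f$ and $P=\sigma v$. Over $H$ the Liouville form is
$P\cdot d\vartheta+\sigma\,dz$. Consider the box
$$
B=\{|P|^2\le3,\ 1\le\sigma\le1.1,\ |z|\le\delta\}\subset\R\times H .
$$
Choose the following functions.
\begin{itemize}
\item $\chi(P)$ is a cut-off function supported in $\{|P|^2<3\}$, equal to $1$ on $\{|P|^2\le2.5\}$.
\item $\kappa(z)$ is a cut-off function supported in $(-\delta,\delta)$, equal to $1$ near $0$ and
non-increasing in $|z|$.
\item $h(\sigma)\ge0$ is supported in $(1,1.1)$ and satisfies $h(\sigma)=\sigma$ at exactly two points
$\sigma_1<\sigma_0$. Moreover $h'(\sigma_1)>1$, $h'(\sigma_0)<1$, and $h'>0$ on $[\sigma_1,\sigma_0]$.
\end{itemize}
Subtract $d(\chi z\kappa h)$ from the Liouville form. The new Liouville field on $B$ is
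$$
Z=P\cdot\partial_P+z\kappa h\,\nabla\chi\cdot\partial_\vartheta
+\bigl(\sigma-\chi h\,(z\kappa)'\bigr)\partial_\sigma+\chi z\kappa h'\,\partial_z .
$$
Thus $P$ grows exponentially. Where $\chi=1$, the last two terms form a planar vector field of divergence
$1$. Since $(z\kappa)'\le1$, and $h<\sigma$ wherever $h'=0$, its only zeros are the source $(\sigma_0,0)$
and the saddle $(\sigma_1,0)$. The positive divergence excludes closed orbits and saddle loops. So $Z$
vanishes exactly on the two tori
$$
S_j=\{P=0,\ z=0,\ \sigma=\sigma_j\}\qquad(j=0,1),
$$
and $S_0$ is repelling. By the Poincar\'e-Bendixson theorem, a backward orbit in $B$ either converges to
one of these tori or leaves through the bottom $\{\sigma=1\}$.

Over $T$, the top $\{\sigma=1.1\}$ of $B$ has $z=0$ and $|P|^2=2.42$. The backward orbits of these points
stay in $B$ and converge to $S_0$. The same is then true for the points of the top lying over some
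neighborhood $O\subset H$ of $T$.

\emph{The choice of $k$.} None of the above depends on $k$. Let $K\subset U$ be a compact set containing
$H\cup C$. Choose $k$ so large that $\Phi(K)\subset O$, and that $\widetilde\Phi$ multiplies $\sigma$ by
more than $1.1$ over $K$. Then the translates of $B$ are disjoint, so the modification descends to
$\widehat X$. A point of $\{\sigma=1\}$ over $K$ is identified with a point over $O$ which lies above $B$.
Consequently:
\begin{quote}
$(*)$\quad The backward orbit of a point of $\{\sigma=1\}$ over $K$ enters $B$ through the top, stays in
$B$, and converges to $S_0$.
\end{quote}
Since $\Phi$ contracts $U$ to $T$, every backward orbit enters $B$. By $(*)$, it converges to $S_0$ or to
$S_1$, and no non-constant orbit runs from $S_1$ to $S_1$.

\emph{The handles.} The loose chart $C$ meets $\Lambda$ in a disk which misses $\theta=0$. Choose a Morse
function $m$ on $T^2$ with four critical points. We take its minimum at $\theta=0$, and arrange that this
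disk lies in the stable cell of its maximum. Subtract $\e\,d(\psi\,P\cdot\nabla m)$ from the Liouville form,
where $\psi$ is a cut-off function near $S_0\cup S_1$ and $\e>0$ is small. On $\{P=0\}$ this just adds
$\e\psi\nabla m$ to $Z$. The zeros become non-degenerate, with indices $0,1,1,2$ on $S_0$ and $1,2,2,3$ on
$S_1$. By (F3) the resulting structure is Weinstein.

We have $D\cap B=\{\theta=0,\ z=0\}$, and both functions whose differentials we subtracted vanish there. So
$Z$ is tangent to $D$. It has two zeros on $D$, with indices $0$ and $1$ both in $D$ and in $X$. The stable
manifold of the second zero lies in $D$, and the stable manifolds of the other six zeros miss $D$. So we may
attach these two handles first. By (F4) they form $X_0=T^*D_0$. The other handles are attached away from $D$,
and the handle of index $3$ may be attached last.

Finally, regard $C$ as a subset of $\{\sigma=1\}$. By $(*)$, no orbit meets it twice. It meets the stable set
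of $S_1$ exactly in $C\cap\Lambda$, and this disk lies in the stable manifold of the zero of index $3$. So the
flow carries $C$ to a loose chart for the last attaching sphere, and this chart is disjoint from $D$.
\end{proof}

\subsection{Removing the class modulo $2$}
We now replace $X_0$ by another subcritical domain. This is a variant of carving out a Lagrangian disk, as in
\cite{EGL}.

\begin{prop}\label{replace}
There is a flexible Weinstein domain $X'$ with boundary $N'$ such that
\begin{enumerate}
\item[i)] $N'$ contains $W$ as a Liouville hypersurface,
\item[ii)] $H_3(X';\bk)=0$ for every field $\bk$,
\item[iii)] $c_1(X')=0$,
\item[iv)] some class $\phi'\in H^1(N'\setminus Y;\Z)$ takes the value $1$ on the meridian of $Y$.
\end{enumerate}
\end{prop}

\begin{proof}
First we note that $\partial X_0\setminus\partial D_0$ is contactomorphic to the unit cotangent bundle
$S^*(S^1\times\R^2)$. Indeed, the completion of $X_0$ is $T^*S^1\times T^*\R^2$ with the form
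$\lambda_{\rm can}-\frac12d(\mathbf x\cdot\mathbf p)$, where $(\mathbf x,\mathbf p)\in T^*\R^2$. The unit
cotangent bundle is a cross-section for the Liouville flow off the zero section. On it, the forms
$\lambda_{\rm can}-\frac\tau2d(\mathbf x\cdot\mathbf p)$, $0\le\tau\le1$, are all contact. Moser's method
identifies them by the flow of $\frac12(\mathbf x\cdot\mathbf p)R_\tau$, where $R_\tau$ is the Reeb field. This
flow is complete, since the vector field has linear growth.

Let $Q=S^*(S^1\times D^2_R)$ be the part lying over a solid torus of large radius $R$. Its complement $G$ in
$\partial X_0$ is a small neighborhood of $\partial D_0$. By Proposition \ref{flexible}, the cobordism
$X\setminus{\rm int}\,X_0$ is a product over $G$. For large $R$, this product misses $W$ and the loose chart.
Let $E$ be the rest of the cobordism, so that $X\simeq X_0\cup_QE$.

Embed $S^1\times D^2_R$ in $\R^3$ as an unknotted solid torus. This embeds $Q$ in $S^*\R^3$, which is
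contactomorphic to $J^1S^2=T^*S^2\times\R$. After a contact dilation, we obtain a contact embedding of $Q$ in
the boundary of the subcritical domain
$$
X_0'=D^*S^2\times D^2 .
$$
Smoothly, $\partial X_0'=S^2\times S^3$, and $Q$ is the product of $S^2$ with an unknotted solid torus in $S^3$.
Its complement $G'$ is the product of $S^2$ with the complementary solid torus. Attach to $X_0'$ the union of $E$
and a product cobordism over $G'$. In other words, attach the same handles as before, along the new copy of $Q$.
The result $X'\simeq X_0'\cup_QE$ is flexible. Its boundary is $N'=(N\setminus G)\cup G'$, so i) holds.

ii) Since $X_0\simeq S^1$, excision gives
$$
H_3(X',X_0';\bk)=H_3(E,Q;\bk)=H_3(X,X_0;\bk)=H_3(X;\bk).
$$
Since $X_0'\simeq S^2$, the group $H_3(X';\bk)$ is the kernel of the boundary map from this group to
$H_2(Q;\bk)=H_2(X_0';\bk)=\bk$. Only characteristic $2$ needs an argument. In that case $H_3(X;\bk)$ is
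generated by the following perturbation of $Y_0$:
$$
\{s=x=0,\ y=e^{-r/2}\cos(\pi r/\log a)\}/\widetilde\Phi .
$$
It meets $D$ transversely in exactly one point. The complement of $E$ in $X$ is a tubular neighborhood of
$D\cap X$, with sphere bundle $Q$. So the boundary map sends the generator to the class of a fiber $S^2$ of $Q$.
This class is non-zero, and ii) follows.

iii) The determinant line bundles of $X$ and $X_0'$ are trivial. Over $Q$, two trivializations differ by a class
in $H^1(Q;\Z)=\Z\zeta$. Changing the trivialization on $X$ by a multiple of $\zeta$ makes them agree.

iv) The meridian of the solid torus factor of $G'$ is a longitude of $S^1\times D^2_R$, so $\zeta$ takes the
value $\pm1$ on it. Hence $\phi+j\zeta$ vanishes on it for some $j\in\Z$. This class extends over $G'$, and it
still takes the value $1$ on the meridian of $Y$.
\end{proof}

\begin{proof}[Proof of {\rm Theorem \ref{embedding}}]
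The inclusion $N'\setminus W\to N'\setminus Y$ is a homotopy equivalence. Choose finitely many disjoint isotropic
circles in $N'\setminus W$ which normally generate the kernel of $\phi':\pi_1(N'\setminus W)\to\Z$. Attach
Weinstein $2$-handles along them, with framings for which the trivialization of the determinant line bundle
extends. We obtain a flexible domain $X''$ with $c_1(X'')=0$. Its boundary $N''$ contains $W$, and
$\pi_1(N''\setminus W)=\Z$ is generated by the meridian of $Y$. Thus $N''$ and $X''$ are simply connected.

Attaching $2$-handles does not change $H_3$. So $H_3(X'';\bk)=0$ for every field $\bk$. Hence $H_3(X'';\Z)=0$,
and $H_2(X'';\Z)$ is free. Consider the maps
$$
\pi_2(N''\setminus W)\to H_2(N''\setminus W)\to H_2(N'')\to H_2(X'').
$$
The first is onto by Hopf's theorem, because the group $\Z$ has $H_2=0$. The second is onto because the meridian
has infinite order in $H_1(N''\setminus W)$, so that every class in $H_2(N'')$ has zero intersection number with
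$Y$. The third is onto because $X''$ is obtained from $N''$ by attaching handles of index at least $3$.

Hence a basis of $H_2(X'')$ is represented by disjoint embedded $2$-spheres in $N''\setminus W$. The contact
structure is a trivial complex bundle over each of them, as is $TS^2\otimes\C$. The Stiefel manifold $V_{5,2}$ is
$2$-connected. So the spheres carry formal Legendrian structures. By (F1), we may take them to be a loose
Legendrian link in $N''\setminus W$.

Attach Weinstein $3$-handles along this link. The result is a flexible domain which is simply connected and
acyclic, and whose boundary is simply connected. By the $h$-cobordism theorem it is a ball. By (F2) its boundary
is the standard $S^5$. No handle has touched $W$, so this sphere contains $W$ as a Liouville hypersurface.
\end{proof}

\section{Violation of the inequality}

\subsection{The main theorem}

\begin{thm}\label{main}
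Let $\mathcal U$ be a non-empty open subset of a contact $5$-manifold. For every integer $m\ge1$, the set
$\mathcal U$ contains a connected convex hypersurface $\Sigma$ with contact-type boundary such that
$\chi(\Sigma_-)=m$. In particular no contact $5$-manifold is convex-tight.
\end{thm}

\begin{proof}
The hypersurface $W$ of Theorem \ref{embedding} misses a point of $S^5$, so it lies in the standard $\R^5$. A
contact dilation moves it into a Darboux ball in $\mathcal U$. It has two boundary components, and $\chi(W)=0$.
Now apply Proposition \ref{fold}.
\end{proof}

Thus the conjecture in \cite[\S6.4]{Mori} fails for $S^5$. In dimension five, the convex Thurston-Bennequin
inequality detects neither overtwistedness nor non-fillability, and no uniform upper bound can replace it.

\subsection{Open problems}
We have not been able to extend either theorem to higher dimensions.

\begin{pbm}
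Does the standard $S^{2n+1}$, $n\ge3$, contain a Liouville hypersurface with disconnected boundary?
\end{pbm}

\noindent
By \S3, this is equivalent to the failure of Mori's conjecture in that dimension. Such a hypersurface has non-zero
homology in degree $2n-1$, which exceeds $n+1$. So the analogue of $X$ cannot be Weinstein, and the method of \S4
does not apply.

\begin{pbm}
Does every contact structure on a closed manifold of dimension at least seven converge to a foliation?
\end{pbm}

\noindent
Theorem \ref{affine} and Lemma \ref{double} hold in these dimensions. However, if $M$ is simply connected and the
pages are Weinstein, then the binding is simply connected. It then carries no forms $\omega$ and $\eta$ as in
Theorem \ref{affine}.

\end{document}
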